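\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\degh}{\widehat{\deg}\,}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Ob}{Ob}
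\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\parttitle}[1]{\bigskip\centerline{\bf\large #1}}
\begin{document}

\title[A Kudla--Rapoport formula in every signature]{Special cycles on products of unitary Shimura varieties: a Kudla--Rapoport formula in every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
We consider cycles of isogenies on the product of the arithmetic models of two unitary Shimura varieties, of signatures $(n-r+1,r-1)$ and $(n-r,r)$. These cycles have virtual dimension zero. For all $n$ and $r$, and allowing excess intersection, we express their arithmetic degrees at odd inert primes through Fourier coefficients of central derivatives of incoherent Eisenstein series on $\mathrm U(n,n)$. The case $r=1$ comes from the conjecture of Kudla and Rapoport, proved by Li and Zhang. The general case follows from an identity of cycles on the moduli stack of hermitian finite flat group schemes. We reduce this identity to the theorem of Li and Zhang by torus localization at the group schemes $\alpha_{p^m}$.

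\section{Introduction}

Kudla and Rapoport \cite{KR2} defined moduli spaces $\M(n-r,r)$ of abelian varieties for every signature, and related intersection numbers of special cycles to Eisenstein series when $r=1$. In their introduction they pose the problem of finding such a relation for cycles on products of these spaces, with $r$ arbitrary. In this paper we\\
$\bullet$ single out products which carry special cycles of virtual dimension zero,\\
$\bullet$ compute the arithmetic degrees of these cycles at odd inert primes, and\\
$\bullet$ deduce this computation from an identity of cycles which extends the Kudla--Rapoport conjecture to indefinite hermitian forms.

Let $K$ be an imaginary quadratic field and let $p$ be an odd prime inert in $K$. Write $\M_r=\M(n-r,r)$ for the moduli stack over $O_K$ of principally polarized abelian schemes with a compatible $O_K$-action of signature $(n-r,r)$. Let $a\in\Z[t]$ be a monic polynomial of degree $n$ such that
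\begin{equation}\label{hyp}
\text{$a$ has $n$ distinct positive real roots, and $\ord_pa(0)$ is odd.}
\end{equation}
For $1\le r\le n$, the \emph{special cycle} $\ZZ_r(a)$ is the stack over $\M_{r-1}\times\M_r$ of triples $(A',A,x)$, where $x\in\Hom_{O_K}(A',A)$ and $x^*x$ has characteristic polynomial $a$ over $K$. Here $x^*$ is the adjoint of $x$ for the polarizations.

The obstruction to deforming $x$ lies in a vector bundle $\Ob$ of rank
\[
(r-1)(n-r)+r(n-r+1)=1+(r-1)(n-r+1)+r(n-r).
\]
The right side is the dimension of $\M_{r-1}\times\M_r$. Thus $\ZZ_r(a)$, which may well have positive dimension, carries a virtual $0$-cycle
\begin{equation}\label{virt}
[\ZZ_r(a)]^\vir=\big\{c(\Ob)\cap s(\ZZ_r(a),\M_{r-1}\times\M_r)\big\}_0,
\end{equation}
where $s$ is the Segre class. We shall see that $\ZZ_r(a)$ is proper and supported in characteristic $p$. With the normalization of \cite{KR2}, we put
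\[
\degh\ZZ_r(a)=\deg\,[\ZZ_r(a)]^\vir\cdot\log p .
\]
If $\ZZ_r(a)$ is finite, this is its length times $\log p$.

For the analytic side, let $L$ be a non-degenerate integral hermitian $O_K$-lattice of any signature, with $\ord_p\det L$ odd. Let $\Den(L_\ell)$ be the number of self-dual lattices containing $L_\ell$, and put
\begin{equation}\label{dden}
\partial\!\Den(L_p)=\sum_{L_p\subset\Lambda\subset\Lambda^\vee}\ \prod_{i=1}^{t(\Lambda)-1}\big(1-(-p)^i\big),
\qquad
c_p(L)=\partial\!\Den(L_p)\prod_{\ell\ne p}\Den(L_\ell).
\end{equation}
Here $t(\Lambda)$ is the minimal number of generators of $\Lambda^\vee/\Lambda$. The first expression is the formula of Cho--Yamauchi type for the derivative of the normalized representation density \cite{CY}, \cite[\S3.5]{LZ}. So $c_p(L)\log p$ is the normalized non-archimedean part of the Fourier coefficient indexed by $L$ of the central derivative of an incoherent Eisenstein series on $\mathrm U(n,n)$. For positive definite $L$ this is the series $E(z,s)$ of \cite[\S\S9--10]{KR2}.

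Let $\RR_j(a)$ be the groupoid of pairs $(L,T)$, where $L$ is a self-dual hermitian $O_K$-lattice of signature $(n-j,j)$ and $T$ is a self-adjoint endomorphism of $L$ with characteristic polynomial $a$. Write $L_T$ for $L$ with the form $(Tx,y)$, and set
\[
E'_j(a)=\sum_{(L,T)\in\RR_j(a)/\simeq}\frac{c_p(L_T)}{|\Aut(L,T)|}\cdot\log p .
\]

\begin{theo}\label{main}
Let $a$ satisfy \eqref{hyp} and let $1\le r\le n$.

(i) The stack $\ZZ_r(a)$ is proper and supported in characteristic $p$.

(ii) Its arithmetic degree is
\[
\degh\ZZ_r(a)=\sum_{j=0}^{r-1}(-1)^{r-1-j}E'_j(a).
\]

(iii) If $a$ is irreducible over $\Q$, then
\[
\degh\ZZ_r(a)=\binom{n-1}{r-1}\,E'_0(a).
\]
\end{theo}

No condition is imposed on the order $\Z[t]/(a)$ at $p$ or elsewhere. Part (iii) identifies the automorphic counterpart of these degrees. If $L$ is self-dual and positive definite with Gram matrix $S$, then $(L,T)$ indexes a Fourier term of $E'(\tau S^{-1},0)$ with exponent $\tr T$. Hence, up to the binomial factor, the degrees in \emph{every} signature are given by one function of $\tau$, the sum of these restrictions of $E'(z,0)$ over all $L$.

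The theorem comes from a finer statement about cycles. Let $W$ be the ring of Witt vectors of $\F=\bar\F_p$, and let $D$ be a positive integer with $\ord_pD$ odd. Let $\N$ be the moduli stack over $W$ of abelian schemes $A$ with an $O_K$-action of signature $(n-j,j)$ and a compatible polarization $\lambda$ of degree $D^2$. Let $\pi:\YY^\pm\to\N$ classify the $O_K$-linear isogenies $x:A\to B$, with $(B,\lambda_B)$ in $\M_{j\pm1}$, such that $x^\vee\lambda_Bx=\lambda$. The stacks $\YY^\pm$ are supported in characteristic $p$ and have virtual classes of dimension $j(n-j)$.

\begin{theo}\label{cycles}
The stack $\N$ is flat over $W$, of relative dimension $j(n-j)$, and there is an equality of cycles on its special fiber
\[
\pi_*[\YY^+]^\vir+\pi_*[\YY^-]^\vir=\sum_{C}c_p(L_C)\,[C_\F].
\]
Here $C$ runs over the irreducible components of $\N$, and $L_C$ is the hermitian lattice $H_1(A,\Z)$, of signature $(n-j,j)$, at a complex point of $C$.
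\end{theo}

For $j=0$ the stack $\YY^-$ is empty, and Theorem \ref{cycles} amounts to the conjecture of \cite{KR1}, \cite{KR2}, which was proved by Li and Zhang \cite{LZ}. Their theorem is an input to our proof. The later versions of the conjecture, for ramified primes \cite{LL}, \cite{HLSY}, Iwahori level \cite{CHLZ} and Hecke operators \cite{Ho}, all concern signature $(n-1,1)$, where special cycles are intersections of divisors. In general signature, virtual classes of special cycles were constructed by Madapusi \cite{Ma}. Correspondences in characteristic $p$ between Shimura varieties of different signatures were used by Helm, Tian and Xiao \cite{HTX} and by Xiao and Zhu \cite{XZ} to produce Tate cycles.

The proof uses neither divisors nor uniformization. By passing to $\ker\lambda$, we turn Theorem \ref{cycles} into an identity on the stack $\QQ$ of hermitian finite flat group schemes. The theorem of Li and Zhang gives the multiplicities along those components of $\QQ_\F$ which come from signature $(n,0)$, but there are many other components. Now finite group schemes such as $\alpha_{p^m}$, unlike abelian varieties, have tori of automorphisms. Localization for these tori attaches \emph{residues} to a cycle on $\QQ_\F$. We show that a top-dimensional cycle is determined by its residues and by the multiplicities just mentioned. The residues of the right side of the identity vanish. Those of the two terms on the left are the reciprocals of opposite weights, up to a common factor, so they cancel.

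The identity was suggested by the use of hermitian torsion sheaves in the work of Feng, Yun and Zhang \cite{FYZ} over function fields. The computation in section \ref{residues} is modeled on the shuffle formula for cohomological Hall algebras \cite{KS}. The indexing by characteristic polynomials follows the derived CM cycles of W.~Zhang \cite{Zh}.

We do not obtain an identity of complete generating series. This would require the terms in which $a$ has multiple or non-positive roots, as well as the archimedean place, the ramified primes and $p=2$, none of which is treated here.

Part I sets up the global cycles. Part II studies cycles on the stacks of finite group schemes. Part III proves the two theorems, and Part IV describes the simplest case.

\bigskip
\centerline{\it Notation and conventions}

We fix embeddings of $K$ into $\C$ and of $O=O_K\otimes\Z_p$ into $W$. Stacks are taken over $W$ unless otherwise stated. Dimensions are absolute, so that $\Spec W$ has dimension $1$. Chow groups $A_*$ have rational coefficients \cite[Ch.~20]{Fu}, and for quotient stacks they are those of \cite{EG1}. In degrees, a point is weighted by the inverse of the order of its automorphism group.

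A module or complex $M$ with $O$-action on a $W$-scheme splits as $M^0\oplus M^1$, where $O$ acts on $M^0$ through the fixed embedding and on $M^1$ through its conjugate. Duals of abelian schemes and of group schemes are given the conjugate of the transposed action.

A morphism $f$ of derived stacks is \emph{quasi-smooth} if its tangent complex is perfect of amplitude $[-1,1]$. It then has a virtual pull-back $f^!$, which is functorial and commutes with base change and proper push-forward \cite{Man}, \cite{Kh}. The virtual class of a stack quasi-smooth over $W$ is the virtual pull-back of $[\Spec W]$.

\tableofcontents

\parttitle{Part I: The global moduli problem and special cycles}

\section{The global moduli problem}\label{global}

\subsection{}\label{defo}
For an abelian scheme or a $p$-divisible group $X$, let $\Fil(X)$ be the Hodge filtration in its de Rham homology. The quotient by it is $\Lie(X)$. In signature $(n-r,r)$ the ranks of $\Fil(X)^0$ and $\Lie(X)^0$ are $r$ and $n-r$. A finite locally free commutative group scheme $G$ is locally the kernel of an isogeny $X\to X'$, and has intrinsic perfect complexes
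\[
\Fil(G)=[\Fil(X)\to\Fil(X')],\qquad \Lie(G)=[\Lie(X)\to\Lie(X')]
\]
in degrees $0$ and $1$. The second is the Lie complex of $G$, and the first is the shifted co-Lie complex of the Cartier dual. For any two such objects with $O$-action on these complexes, put
\[
\langle X,X'\rangle=R\mathcal Hom\big(\Fil(X)^0,\Lie(X')^0\big).
\]
Duality identifies the analogous complex for the index $1$ with $\langle X'^\vee,X^\vee\rangle$.

We use Grothendieck--Messing theory in the derived form due to Gardner, Madapusi and Mondal \cite{GM}, \cite{MM}; see also \cite{Ma}. Over a ring in which $p$ is nilpotent, $p$-divisible groups and finite locally free commutative $p$-group schemes embed fully faithfully into the perfect $F$-gauges with Hodge--Tate weights in $\{0,1\}$. These embeddings respect base change, exact sequences and Cartier duality. Such $F$-gauges are also defined over animated rings. Deforming them, or morphisms between them, along a square-zero extension is equivalent to deforming their Hodge filtrations.

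Consequently, each moduli stack below has a derived enhancement along its special fiber, whose tangent complex is that of the corresponding problem for Hodge filtrations. This is all that we shall use of $F$-gauges. Since $p$ is odd, imposing self-duality on a diagram replaces its tangent complex by the invariants of the duality involution. This involution exchanges the parts of index $0$ and $1$, so the invariants are the part of index $0$.

\subsection{}
For example, $\M_r$ is smooth over $W$ with tangent bundle $\langle A,A\rangle$. The map $\ZZ_r(a)\to\M_{r-1}\times\M_r$ is finite and unramified, as in \cite[\S2]{KR2}. Its derived enhancement is quasi-smooth with normal bundle
\[
\Ob=\langle A',A\rangle\oplus\langle A,A'\rangle,
\]
so its virtual class is \eqref{virt}. We let $\ZZ_0(a)$ and $\ZZ_{n+1}(a)$ be empty. The stack $\N$ has tangent complex
\begin{equation}\label{TN}
\big[\langle A,A\rangle\oplus\langle A^\vee,A^\vee\rangle\longrightarrow\langle A,A^\vee\rangle\big]
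\end{equation}
in degrees $0$ and $1$. Its generic fiber is smooth of dimension $j(n-j)$. The maps $\pi:\YY^\pm\to\N$ are projective, since $x$ is determined by its kernel, a subgroup of $\ker\lambda$.

\subsection{}
Let $\CC_j(a)$ be the stack of triples $(A,\lambda_0,T)$, where $(A,\lambda_0)$ is in $\M_j$ and $T$ is a self-adjoint $O_K$-linear endomorphism with characteristic polynomial $a$. Take $D=|a(0)|$. As the roots of $a$ are positive, $\lambda_0T$ is a polarization, and we obtain an unramified morphism
\[
\iota:\CC_j(a)\longrightarrow\N,\qquad (A,\lambda_0,T)\longmapsto(A,\lambda_0T).
\]
The obstruction to extending $\lambda_0$ embeds the normal cone of $\iota$ into the bundle $\langle A,A^\vee\rangle$ of rank $j(n-j)$. This gives a refined Gysin map $\iota^!$ over all of $\Spec W$, which commutes with proper push-forward and with specialization. Along the special fiber it is the virtual pull-back for the derived enhancement. By the definitions, there are identifications of derived stacks
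\begin{equation}\label{fiber}
\YY^+\times_\N\CC_j(a)=\ZZ_{j+1}(a),\qquad \YY^-\times_\N\CC_j(a)=\ZZ_j(a).
\end{equation}
In both cases $T=x^*x$, and in the second we replace $x$ by $x^*$.

\begin{lem}\label{CM}
(i) The stack $\CC_j(a)$ is proper over $W$. Its generic fiber is \'etale, with groupoid of geometric points $\RR_j(a)$.

(ii) Assertion (i) of Theorem \ref{main} holds.
\end{lem}
\begin{proof}
(i) The stack is finite over $\M_j$, because $\tr(T^*T)$ is fixed. Each $A$ has complex multiplication by the CM algebra $K[t]/(a)$ of degree $2n$, hence potentially good reduction. Properness follows from the valuative criterion. In characteristic zero the eigenvalues of $T$ on each eigenspace for $K$ are distinct, so a $T$-stable Hodge filtration is rigid.

A complex point consists of a pair $(L,T)$ in $\RR_j(a)$ and a $T$-stable negative $j$-plane in $L\otimes\mathbb R$, by \cite[\S3]{KR2}. The eigenlines of $T$ are mutually orthogonal, so there is exactly one such plane.

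(ii) Properness follows from (i) and \eqref{fiber}. At a point of characteristic different from $p$, the $p$-adic Tate modules of $A'$ and $A$ are self-dual hermitian $O$-lattices. Then $\det(x^*x)$ has even valuation, contrary to \eqref{hyp}.
\end{proof}

\parttitle{Part II: Finite group schemes}

\section{The moduli stacks of finite group schemes}\label{finite}

\subsection{}
An \emph{$O$-group} is a finite locally free commutative $p$-group scheme $G$ with an action of $O$. Its \emph{charge} $\delta(G)$ is the rank of the complex $\Lie(G)^0$. If $G\subset X$ and $X$ has signature $(n-j,j)$, then $X/G$ has signature $(n-j-\delta(G),j+\delta(G))$. We have $\delta(G^\vee)=-\delta(G)$, and the charge vanishes in characteristic zero. A \emph{hermitian group} is an $O$-group $Q$ with an $O$-linear skew-symmetric isomorphism $Q\simeq Q^\vee$. It has charge zero.

We consider the following stacks:\\
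$\bullet$ $\GG^\delta_m$ classifies $O$-groups of order $p^m$ and charge $\delta$;\\
$\bullet$ $\QQ_d$ classifies hermitian groups of order $p^{2d}$;\\
$\bullet$ $\FF$ classifies hermitian groups $Q$ with a chain $0=I_0\subset\dots\subset I_s$ of isotropic $O$-subgroups, where the orders and charges of the $G_i=I_i/I_{i-1}$ are prescribed;\\
$\bullet$ $\LL^\delta$ is the special case of $\FF$ which classifies pairs $G\subset Q$ with $G=G^\perp$ of charge $\delta$.\\
We write $\LL^\pm$ for $\LL^{\pm1}$, and omit indices when they are clear. Framing the coordinate ring exhibits $\GG$ and $\QQ$ as quotients of affine schemes of finite type by general linear groups. Put $Q'=I_s^\perp/I_s$. There are morphisms
\begin{equation}\label{hall}
\GG\times\dots\times\GG\times\QQ\ \overset{\rho}{\longleftarrow}\ \FF\ \overset{\pi}{\longrightarrow}\ \QQ,
\end{equation}
where $\rho$ records $(G_1,\dots,G_s,Q')$ and $\pi$ records $Q$. The morphism $\pi$ is projective.

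The chain and its orthogonal form a filtration of $Q$ with graded pieces
\[
(P_1,\dots,P_{2s+1})=(G_1,\dots,G_s,Q',G_s^\vee,\dots,G_1^\vee).
\]
By \ref{defo}, the tangent complexes over $W$ are
\begin{equation}\label{tangent}
\Theta_\GG=\langle G,G\rangle\oplus\langle G^\vee,G^\vee\rangle,\qquad
\Theta_\QQ=\langle Q,Q\rangle,\qquad
\operatorname{gr}\Theta_\FF=\bigoplus_{u\ge v}\langle P_u,P_v\rangle .
\end{equation}
The last formula says that $\Theta_\FF$ is the complex of maps preserving the filtration. The tangent complex of $\rho$ consists of the terms with $u>v$. Thus all these stacks are quasi-smooth over $W$, and $\rho$ is quasi-smooth.

The rank of $\langle P,P'\rangle$ is $-\delta(P)\delta(P')$. Hence $\GG^\delta$, $\QQ$ and $\LL^\delta$ have virtual dimensions $1-2\delta^2$, $1$ and $1-\delta^2$, and $\rho$ has relative virtual dimension $\sum_i\delta(G_i)^2$.

\subsection{}
Let $b(d)$ be the number of ordered pairs of partitions of total size $d$.

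\begin{prop}\label{count}
The special fiber of $\GG^\delta$ has dimension at most $-\delta^2$. The special fiber of $\QQ_d$ has dimension $0$, and has $b(d)$ irreducible components of that dimension.
\end{prop}
\begin{proof}
We count points over finite fields $\F_q\supset\F_{p^2}$. Consider the category of quadruples $N=(M,M',f,v)$, where $M$ and $M'$ are $W(\F_q)$-modules of finite length, and $f:M'\to M$ and $v:M\to M'$ satisfy $fv=p$ and $vf=p$. These are the modules of finite length over a hereditary order. Each is a direct sum of uniserial objects $I(l,\epsilon)$, of length $l\ge1$, with top in $M$ if $\epsilon=1$ and in $M'$ if $\epsilon=-1$. The composition factors alternate between the two sides.

Let $n_l^\pm$ be the multiplicity of $I(l,\pm1)$ in $N$. Let $\delta_N$ be the length of $M$ minus that of $M'$, and write $e(\cdot)$ for the length of an endomorphism ring. We claim that
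\begin{equation}\label{end}
2e(N)=e(M)+e(M')+\delta_N^2+2\sum_{l\text{ odd}}n_l^+n_l^- .
\end{equation}
Let $I$ and $J$ be uniserial, and let $l$ be the smaller of their lengths. The length of $\Hom(I,J)$ is the number of $i\in[1,l]$ for which the quotient of $I$ and the subobject of $J$ of length $i$ are isomorphic. It follows that the lengths of $\Hom(I,J)$ and $\Hom(J,I)$ add up to $l+\delta_I\delta_J$. On the other hand, the modules underlying $I$ and $J$ are cyclic. The lengths of $\Hom(M_I,M_J)$ and $\Hom(M'_I,M'_J)$ therefore add up to $l$, unless $I$ and $J$ have the same odd length and opposite signs, when the sum is $l-1$. Summing over all ordered pairs of summands gives \eqref{end}.

Let $V(M,M')$ be the set of pairs $(f,v)$ on given modules. Its orbits under $\Aut M\times\Aut M'$ are the isomorphism classes of objects $N$, and the orbit of $N$ has $q^{e(M)+e(M')-e(N)}(1+O(q^{-1}))$ elements. By \eqref{end},
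\[
|V(M,M')|=O\big(q^{(e(M)+e(M')-\delta_N^2)/2}\big).
\]
The Dieudonn\'e module of an $O$-group is a sum $M^0\oplus M^1$, and the charge is, up to sign, the difference of the two lengths. Frobenius and Verschiebung exchange the summands. They amount to an element of $V(M^0,\sigma^*M^1)\times V(M^1,\sigma^*M^0)$. Dividing by $|\Aut M^0|\,|\Aut M^1|$, we see that the groupoid $\GG^\delta(\F_q)$ has mass $O(q^{-\delta^2})$.

For a hermitian group, $M^1$ is dual to $M=M^0$, and the second pair of maps is the transpose of the first. So $\QQ_d(\F_q)$ has mass $\sum_M|V(M,M)|/|\Aut M|$, where $M$ runs over the modules of length $d$. Now $M\simeq M'$ if and only if $n_l^+=n_l^-$ for all odd $l$. Indeed, $n^+_{2i-1}-n^-_{2i-1}$ is the difference between the numbers of cyclic summands of length at least $i$ in $M$ and in $M'$. By \eqref{end}, such an $N$ contributes $1+O(q^{-1})$ if all its summands have even length, and $O(q^{-1})$ otherwise. There are $b(d)$ objects of the first kind. The assertions now follow from the Lang--Weil estimate.
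\end{proof}

A quasi-smooth stack whose dimension does not exceed its virtual dimension is a classical local complete intersection. We conclude:

\begin{cor}\label{lci}
The stacks $\QQ$, $\GG^0$ and $\GG^{\pm1}$ are classical local complete intersections, and the first two are flat over $W$. The group $A_0(\QQ_{d,\F})$ is the group of top-dimensional cycles, and has dimension $b(d)$.\qed
\end{cor}

\subsection{}\label{types}
In characteristic zero, a hermitian group over an algebraically closed field is of the form $\Lambda^\vee/\Lambda$ for an integral hermitian $O$-lattice $\Lambda$. It is determined by its elementary divisors. These form a partition, the \emph{type} of $\Lambda$, whose size we denote by $|\Lambda|$. The irreducible components $\QQ(\Lambda)$ of $\QQ_d$ are thus indexed by the types of size $d$.

Let $\mathbb E$ be the principally polarized $p$-divisible group of signature $(1,0)$ over $W$. The form on $\Lambda$ defines a polarization of $\mathbb E\otimes_O\Lambda$. Let $Q_\Lambda$ be its kernel. Since $\Fil(\mathbb E)^0=0$, the complex $\Theta_\QQ$ vanishes at $Q_\Lambda$. Hence $Q_\Lambda:\Spec W\to\QQ$ is \'etale. Its special fiber is an open point of $\QQ_\F$. The multiplicity of $[\QQ(\Lambda')_\F]$ at this point is $1$ if $\Lambda'$ has the type of $\Lambda$, and $0$ otherwise.

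\section{Localization}\label{localization}

\subsection{}
Let $\T$ be a split torus and let $\XX$ be a quotient stack. Write $\XX^\T$ for the stack of objects of $\XX$ with an action of $\T$, the stack of graded points of \cite{HL}. A perfect complex on $\XX$, pulled back to $\XX^\T$, is the sum of a \emph{fixed} part of weight zero and a \emph{moving} part. Let $R_i$ be the space of homogeneous rational functions of degree $i$ on $X_*(\T)\otimes\Q$. We need the following form of the virtual localization formula.

\begin{lem}\label{loc}
There are homomorphisms
\[
\loc:A_i(\XX)\longrightarrow\prod_kA_k(\XX^\T)\otimes R_{k-i}
\]
with the following properties.

(a) They commute with projective push-forward and with exterior products over $\F$, and take Chern classes to equivariant Chern classes. On the substack where $\T$ acts trivially, $\loc$ is the identity.

(b) Let $f$ be quasi-smooth, and let $N_f$ be the moving part of its tangent complex. Then $f^\T$ is quasi-smooth, its tangent complex is the fixed part, and
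\[
\loc\circ f^!=\mathrm e(N_f)^{-1}\cdot(f^\T)^!\circ\loc .
\]
\end{lem}

Here $\mathrm e(N_f)$ is the equivariant Euler class. Its leading term is the product of the weights, taken with their virtual multiplicities. Its other terms lower the dimension.

\begin{proof}
Write $\XX=[X/\Gamma]$, with $\Gamma$ a product of general linear groups. Then $\XX^\T$ is the disjoint union of the stacks $[X^\gamma/\Gamma_\gamma]$. Here $\gamma:\T\to\Gamma$ is taken up to conjugacy, and $\Gamma_\gamma$ is its centralizer. Restrict a class along $\Gamma_\gamma\times\T\to\Gamma$, and choose a finite-dimensional approximation $U/\Gamma_\gamma$ to the classifying stack of $\Gamma_\gamma$. We obtain a $\T$-equivariant class on $(X\times U)/\Gamma_\gamma$, whose fixed locus is $(X^\gamma\times U)/\Gamma_\gamma$. By \cite{EG2}, after the characters of $\T$ are inverted, it is the push-forward of a unique class on the fixed locus. Multiplying that class by $\mathrm e(\Lie\Gamma/\Lie\Gamma_\gamma)$ defines $\loc$. Part (a) is clear.

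For (b), first let $f:X\to Y$ be a quasi-smooth map of quasi-projective $\T$-schemes. Since $f^!$ commutes with push-forward, we may replace $Y$ by its fixed locus. The assertion is then the formula of Graber and Pandharipande \cite{GP} in relative form, and the proof in \cite{CKL} applies over $W$. Namely, resolve $N_f$ by bundles $[N_0\to N_1]$. The conormal sheaf of the inclusion $i$ of the fixed locus in $X$ is a quotient of $N_0^\vee$. This gives a Gysin map with $i^!i_*=\mathrm e(N_0)$, and functoriality of virtual pull-backs gives $i^!f^!=\mathrm e(N_1)(f^\T)^!$.

Applied to torsors, this case shows that $\loc$ is independent of the presentation. It implies (b), since a morphism of quotient stacks comes from an equivariant map of suitable presentations.
\end{proof}

\begin{lem}\label{flat}
The class $\loc[\QQ(\Lambda)_\F]$ vanishes on the part of $\QQ_\F^\T$ where $\T$ acts non-trivially.
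\end{lem}
\begin{proof}
A torus acts trivially on an \'etale group scheme. So the corresponding open and closed part of $\QQ^\T$ is supported in characteristic $p$, and intersection with the principal divisor $p=0$ kills every class on it. Apply Lemma \ref{loc}(b) to $\QQ_\F\to\QQ$.
\end{proof}

\subsection{}\label{graded}
Let $\nu=(\nu_1,\dots,\nu_h)$ be a partition, possibly empty. Let $\T=\Gm^h$, with coordinate characters $z_1,\dots,z_h$. Let $J_b=\alpha_{p^{\nu_b}}\subset\mathbb G_{a,\F}$, with $\T$ acting by the scalars $z_b$ and $O$ acting by scalars through $O\to\F$. Give $H_b=J_b\oplus J_b^\vee$ the hyperbolic form, and put
\[
Q(\nu,\Lambda)=Q_{\Lambda,\F}\oplus H_1\oplus\dots\oplus H_h ,
\]
with trivial action on the first summand. This is a point of $\QQ_d^\T$, for $d=|\nu|+|\Lambda|$.

The weights in the Dieudonn\'e module of $J_b$, and in the cohomology of $\Fil(J_b)$ and $\Lie(J_b)$, are positive powers of $z_b$. For $J_b^\vee$ they are negative powers. It follows that a $\T$-stable subquotient $G$ of $Q(\nu,\Lambda)$ is the direct sum of a subquotient $G_0$ of $Q_\Lambda$ and of subquotients of the groups $J_b$ and $J_b^\vee$. We call the non-zero terms of the second kind the \emph{moving summands} of $G$. It also follows that $\langle P,P'\rangle$ has no fixed part if $P$ and $P'$ are subquotients of two different groups among $Q_\Lambda$, $J_b$, $J_b^\vee$.

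Let $\chi(G)$ be the character of the complex $\Lie(G)^0$. If $\alpha_p$ has weight $z$ and $O$ acts on it with index $i$, its Lie complex has weight $z$ and index $i$ in degree $0$, and weight $z^p$ and index $1-i$ in degree $1$. Applying this also to the Cartier dual and using d\'evissage, we find that $\Fil(G)^0$ has character $-\chi(G)$, and that $\chi(G^\vee)$ is dual to the character of $\Lie(G)^1$. So
\begin{equation}\label{char}
\text{$\langle P,P'\rangle$ has character }-\chi(P)^*\chi(P'),
\end{equation}
where $*$ denotes the dual. For $J=J_b$, $m=\nu_b$ and $z=z_b$ we obtain
\begin{equation}\label{chiJ}
\big(\chi(J),\chi(J^\vee)\big)=
\begin{cases}
(z,\,-z^{-p^m})&\text{if $m$ is odd,}\\
(z-z^{p^m},\,0)&\text{if $m$ is even.}
\end{cases}
\end{equation}
Let $\|\chi\|^2$ be the sum of the squares of the coefficients of $\chi$, and put
\[
\kappa(G)=\tfrac12\big(\|\chi(G)\|^2+\|\chi(G^\vee)\|^2\big).
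\]
Each moving summand is a group $\alpha_{p^i}$ or its dual, with $\T$ acting through a non-trivial character, and has $\kappa=1$. Different summands have no weight in common. Hence
\begin{equation}\label{kappa}
\kappa(G)=\delta(G_0)^2+\#\{\text{moving summands of }G\}.
\end{equation}

\begin{lem}\label{fixed}
(i) At a subquotient $G$ of $Q(\nu,\Lambda)$, the fixed part of $\Theta_\GG$ has rank $-2\kappa(G)$.

(ii) At a point of $\FF^\T$ above $Q(\nu,\Lambda)$ where $\T$ acts trivially on $Q'$, the fixed part of $\Theta_\FF$ has rank $-h-\sum_i\kappa(G_i)$.

(iii) Each of $J_b$ and $J_b^\vee$ defines an open substack of $\GG^\T$ isomorphic to $\BB=[\Spec\F/\Gm]$, with trivial derived structure.

(iv) The point $Q(\nu,\Lambda)$ is open in $\QQ_\F^\T$, and has dimension $-h$.
\end{lem}
\begin{proof}
Part (i) follows from \eqref{tangent} and \eqref{char}. In (ii) the same formulas give the rank
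\[
-\tfrac12\Big(\|\chi(Q)\|^2+\sum\nolimits_u\|\chi(P_u)\|^2\Big).
\]
Here $\|\chi(Q)\|^2=2h$ by \eqref{chiJ}, and $\chi(Q')=\delta(Q')=0$.

For (iii), consider a graded deformation of $\alpha_{p^m}$ over an artinian local $W$-algebra. Its coordinate ring is generated by an element $y$ of degree one, unique up to a unit. For reasons of degree $y^{p^m}=0$, and the comultiplication is $y\mapsto y\otimes1+1\otimes y$. These two conditions force $p=0$, since the binomial coefficients $\binom{p^m}{i}$ with $0<i<p^m$ have greatest common divisor $p$. The action of $O$ is by scalars, and lifts uniquely. This gives the open substack $\BB$. Its dimension $-1$ is the virtual dimension, by (i). The case of $J_b^\vee$ follows by duality.

Finally, the fixed part of $\Theta_\QQ$ at $Q(\nu,\Lambda)$ is the sum of the fixed parts of $\Theta_\GG$ at the $J_b$. By (iii) it has no cohomology in degree $0$, so the point is open. Its automorphism group is the product of $\Gm^h$ and a finite group.
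\end{proof}

\section{Residues}\label{residues}

\begin{defn}
Let $Y\in A_0(\QQ_{d,\F})$ and $|\nu|+|\Lambda|=d$. The \emph{residue} $\Res_{\nu,\Lambda}(Y)\in R_{-h}$ is the coefficient of the open point $Q(\nu,\Lambda)$ in the term of dimension $-h$ of $\loc(Y)$.
\end{defn}

For $\nu=\emptyset$ this is the multiplicity of $Y$ at $Q_\Lambda$.

\begin{theo}\label{detect}
If all residues of $Y\in A_0(\QQ_{d,\F})$ vanish, then $Y=0$.
\end{theo}
\begin{proof}
There are $b(d)$ pairs $(\nu,\Lambda)$, and $b(d)$ is the dimension of $A_0(\QQ_{d,\F})$. It therefore suffices to construct $b(d)$ cycles whose matrix of residues is triangular, with non-zero diagonal entries.

\emph{Step 1: the cycles.} For odd $m$, let $c_m\in A_{-1}(\GG^1_{m,\F})$ be the fundamental cycle of $\GG^1_m$, a stack supported in characteristic $p$. For even $m$, let $c_m\in A_0(\GG^0_{m,\F})$ be a class whose push-forward to $\GG^0_m$ is
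\[
c_1\big(\det\Lie(G)^0\big)\cap[\GG^0_m].
\]
Such a class exists because this line bundle is trivial on the generic fiber. For a partition $\mu=(\mu_1,\dots,\mu_s)$ and a type $\Lambda'$ with $|\mu|+|\Lambda'|=d$, use the special fiber of \eqref{hall} to define
\[
Y(\mu,\Lambda')=\pi_*\rho^!\big(c_{\mu_1}\times\dots\times c_{\mu_s}\times[\QQ(\Lambda')_\F]\big).
\]
The relative virtual dimension of $\rho$ is the number of odd parts of $\mu$, so this class lies in $A_0(\QQ_{d,\F})$. By Lemma \ref{loc}, its localization is the push-forward of
\begin{equation}\label{product}
\mathrm e(N_\rho)^{-1}\cdot(\rho^\T)^!\big(\loc c_{\mu_1}\times\dots\times\loc c_{\mu_s}\times\loc[\QQ(\Lambda')_\F]\big).
\end{equation}

\emph{Step 2: triangularity.} Consider a connected component of $\FF_\F^\T$ above the point $Q(\nu,\Lambda)$ which contributes to $\Res_{\nu,\Lambda}Y(\mu,\Lambda')$. By Lemma \ref{flat}, the torus acts trivially on $Q'$. Put $\kappa_i=\kappa(G_i)$.

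If $\kappa_i=0$, then $\T$ acts trivially on $G_i$ and $\mu_i$ is even, so $\loc c_{\mu_i}$ has dimension $0$. If $\kappa_i\ge1$, the relevant component of $\GG^\T$ is supported in characteristic $p$. By Lemma \ref{loc}, $\loc c_{\mu_i}$ is then obtained from $[\GG^\T]^\vir$ by applying equivariant Chern classes. By Lemma \ref{fixed}(i), all its terms have dimension at most $1-2\kappa_i$. By Lemma \ref{fixed}(i) and (ii), the relative virtual dimension of $\rho^\T$ is $-h+\sum\kappa_i$. Hence all terms of \eqref{product} have dimension at most
\[
-h-\sum_{\kappa_i\ge1}(\kappa_i-1).
\]
A contribution to the residue therefore requires $\kappa_i\le1$ for every $i$. By \eqref{kappa}, each $G_i$ then has at most one moving summand.

Since $\T$ acts trivially on $Q'$, the group $I_s\cap H_b$ is Lagrangian in $H_b$. So each $H_b$ supplies a moving summand to some $G_i$, and $h\le s$. Suppose that $h=s$. Then there is a permutation $w$ such that $G_i$ has the single moving summand $I_s\cap H_{w(i)}$. This Lagrangian lies in $J_{w(i)}$ or in $J_{w(i)}^\vee$, so it equals one of them. Thus $\nu_{w(i)}\le\mu_i$.

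We have shown that $\Res_{\nu,\Lambda}Y(\mu,\Lambda')$ vanishes unless
\[
h<s,\qquad\text{or}\qquad h=s\text{ and }|\nu|<|\mu|,\qquad\text{or}\qquad\nu=\mu .
\]

\emph{Step 3: the diagonal.} Let $\nu=\mu$. Then $Q'=Q_\Lambda$, and each $G_i$ is $J_{w(i)}$ or $J_{w(i)}^\vee$, for a permutation $w$ which preserves $\mu$. By \ref{types}, the residue vanishes unless $\Lambda$ and $\Lambda'$ have the same type. Assume that they do.

The choice $G_i=J_{w(i)}^\vee$ contributes nothing, by \eqref{chiJ}. For odd $\mu_i$ this group has charge $-1$, and for even $\mu_i$ the line $\det\Lie(G_i)^0$ has weight zero. At $G_i=J_{w(i)}$, the leading term of $\loc c_{\mu_i}$ is a non-zero multiple of $[\BB]$. This follows from Lemma \ref{fixed}(iii), together with the fact that for even $\mu_i$ the torus acts on $\det\Lie(G_i)^0$ by the non-trivial character $z_{w(i)}^{1-p^{\mu_i}}$.

So there is one flag for each $w$. At this flag $\rho^\T$ is \'etale, since the tangent complex of $\rho$ has no fixed part. Its contribution is a positive number times a non-zero rational function. It remains to see that this function is independent of $w$.

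The factors involving a single $H_b$ depend only on $b$. Those involving $Q'$ are trivial, since $\chi(Q')=0$. For $i<i'$, put $b=w(i)$ and $b'=w(i')$. By \eqref{tangent} and \eqref{char}, the part of $N_\rho$ involving both indices has character
\[
-\chi(H_{b'})^*\chi(J_b)-\chi(J_b^\vee)^*\chi(H_{b'}).
\]
The product of the weights of a virtual representation of rank zero is unchanged by duality. Dualizing the second term, we see that the corresponding factor is the product of the weights of $\chi(H_{b'})^*\chi(H_b)$. For the same reason this product is symmetric in $b$ and $b'$. Hence the function is independent of $w$, and the residue is non-zero.
\end{proof}

\parttitle{Part III: Arithmetic intersection numbers}

\section{The local identity}

Let $d$ be odd. The stacks $\LL^\pm$ over $\QQ_d$ are supported in characteristic $p$ and have virtual dimension $0$.

\begin{theo}\label{local}
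There is an equality of cycles on $\QQ_{d,\F}$,
\[
\pi_*[\LL^+]^\vir+\pi_*[\LL^-]^\vir=\sum_{|\Lambda|=d}\partial\!\Den(\Lambda)\,[\QQ(\Lambda)_\F].
\]
\end{theo}
\begin{proof}
By Theorem \ref{detect}, it suffices to compare the residues $\Res_{\nu,\Lambda}$.

First let $\nu=\emptyset$. On the right we get $\partial\!\Den(\Lambda)$, by \ref{types}. Let $n$ be the rank of $\Lambda$. The fiber of $\LL^-$ over $Q_\Lambda$ is empty, since there is no signature $(n+1,-1)$. The fiber of $\LL^+$ classifies the principally polarized $p$-divisible groups $X$ of signature $(n-1,1)$ with an isogeny $\mathbb E\otimes_O\Lambda\to X$ which induces the given polarization. This is the special cycle $\ZZ(\Lambda)$ in the Rapoport--Zink space of \cite{KR1}. For a basis $x_1,\dots,x_n$ of $\Lambda$, it is the derived intersection of the Cartier divisors $\ZZ(x_i)$. By Riemann--Roch, the degree of its virtual class is the Euler characteristic of its derived structure sheaf. The theorem of Li and Zhang \cite[Theorem 1.2.1]{LZ} states that
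\[
\chi\big(\mathcal O_{\ZZ(x_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\mathcal O_{\ZZ(x_n)}\big)=\partial\!\Den(\Lambda).
\]
So the two sides have the same multiplicity at $Q_\Lambda$.

Now let $\nu$ have $h\ge1$ parts. The residue of the right side is zero by Lemma \ref{flat}. By Lemma \ref{loc},
\[
\loc\pi_*[\LL^\pm]^\vir=\pi^\T_*\big(\mathrm e(N)^{-1}\cdot[(\LL^\pm)^\T]^\vir\big),
\]
where $N$ is the moving part of the tangent complex of $\LL^\pm$. Let $G\subset Q(\nu,\Lambda)$ be a $\T$-stable Lagrangian. By Lemma \ref{fixed}(ii), the virtual dimension of $(\LL^\pm)^\T$ at $G$ is $1-h-\kappa(G)$. So only components with $\kappa(G)\le1$ contribute.

But $G$ has a moving summand in each $H_b$. By \eqref{kappa}, we must have $h=1$ and $\delta(G_0)=0$, and $G$ is $G_0\oplus J$ or $G_0\oplus J^\vee$, where $J=\alpha_{p^m}$ and $m=\nu_1$. Since $\delta(G)=\pm1$, formula \eqref{chiJ} shows that $m$ is odd. The first case then occurs for $\LL^+$ and the second for $\LL^-$.

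Let $\LL^0_\Lambda$ be the part of $\LL^0$ above the point $Q_\Lambda$ of the special fiber. Consider the two morphisms
\[
\LL^0_\Lambda\times_W\BB\longrightarrow(\LL^\pm)^\T,\qquad (G_0,J)\longmapsto G_0\oplus J,\quad\text{resp.}\quad G_0\oplus J^\vee .
\]
They are \'etale, because the terms of \eqref{tangent} involving two different summands have no fixed part. They are injective on geometric points and bijective on automorphism groups. Hence they are isomorphisms onto the contributing substacks. Their composites with $\pi^\T$ coincide.

The two residues therefore differ only through the leading terms of $\mathrm e(N)^{-1}$. We have $\chi(G_0)=\chi(G_0^\vee)=0$. By \eqref{char} and \eqref{chiJ}, the character of the tangent complex is
\[
-\chi(G)^*\chi(G)-\chi(G^\vee)^*\chi(G^\vee)-\chi(G^\vee)^*\chi(G)=
\begin{cases}
-2+z^{1+p^m}&\text{on $\LL^+$,}\\
-2+z^{-1-p^m}&\text{on $\LL^-$.}
\end{cases}
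\]
The moving weights are opposite, so the two residues add up to zero.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{cycles}]
Let $d=\ord_pD$. The $p$-primary part $Q$ of $\ker\lambda$, with its Weil pairing, defines a morphism $\N\to\QQ_d$. Resolving $Q$ by $A\to A^\vee$, we see that $\Theta_\QQ$ pulls back to the complex \eqref{TN} with one further term $\langle A^\vee,A\rangle$ in degree $-1$. The relative tangent complex is therefore the vector bundle $\langle A^\vee,A\rangle$. So the morphism is smooth of relative dimension $j(n-j)$. By Corollary \ref{lci}, $\N$ is classical and flat over $W$.

A point of $\YY^\pm$ above $(A,\lambda)$ is an $O_K$-stable Lagrangian subgroup of $\ker\lambda$ whose $p$-primary part has charge $\pm1$. Let $\N'\to\N$ be the finite \'etale cover which classifies the $O_K$-stable Lagrangians in the part of $\ker\lambda$ of order prime to $p$. Then
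\[
\YY^\pm=\N'\times_{\QQ}\LL^\pm .
\]
This also holds for the derived enhancements, since a factorization of a morphism of $F$-gauges is the same as a filtration of its cone.

Over a component $C$, the degree of $\N'\to\N$ is $\prod_{\ell\ne p}\Den(L_{C,\ell})$, and $C$ maps to $\QQ(L_{C,p})$. Now pull back the identity of Theorem \ref{local} to $\N'$ and push it forward to $\N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Lemma \ref{CM}(ii).

For (ii), take $D=|a(0)|$, apply $\iota^!$ to the identity of Theorem \ref{cycles}, and take degrees on the proper stack $\CC_j(a)_\F$. By \eqref{fiber}, the left side gives $\deg[\ZZ_{j+1}(a)]^\vir+\deg[\ZZ_j(a)]^\vir$.

On the right, $\iota^![C_\F]$ is the specialization of the corresponding class on the generic fiber, and specialization preserves degrees. On the generic fiber $\N$ is smooth of dimension $j(n-j)$ and $\CC_j(a)$ is \'etale. So the degree is the mass of the groupoid of those geometric points of $\CC_j(a)$ which lie on $C$. By Lemma \ref{CM}(i) these points are pairs $(L,T)$, and the hermitian lattice attached to $\lambda_0T$ is $L_T$. We obtain
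\begin{equation}\label{recursion}
\degh\ZZ_{j+1}(a)+\degh\ZZ_j(a)=E'_j(a),\qquad 0\le j\le n .
\end{equation}
Since $\ZZ_0(a)$ is empty, (ii) follows by induction on $r$.

For (iii), let $F=\Q[t]/(a)$ and $E=F\otimes K$. Then $E/F$ is a CM extension. For a pair $(L,T)$, the space $L\otimes\Q$ is isomorphic to $E$ with the form $\tr_{E/K}(cx\bar y)$, for a unique class $c\in F^\times/N(E^\times)$. The signature is $(n-j,j)$, where $j$ is the number of real places at which $c$ is negative.

The contribution of a class $c$ to $E'_j(a)$ depends only on its images at the finite places. Indeed, suppose that $c/c'$ is the norm of a finite id\`ele of $E$. Multiplication by this id\`ele is a bijection between the two sets of self-dual $T$-stable lattices. It commutes with the norm one group of $E$, and it preserves the localizations of $L_T$.

By class field theory there is an exact sequence
\[
1\longrightarrow F^\times/N(E^\times)\longrightarrow\bigoplus_vF_v^\times/N(E_v^\times)\longrightarrow\{\pm1\}\longrightarrow1 .
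\]
Thus a collection of classes at the finite places with product of signs $(-1)^j$ comes from exactly $\binom nj$ global classes of signature $(n-j,j)$, and no other collection occurs. It follows that
\[
E'_j(a)=\binom nj\,S_{(-1)^j},
\]
with two numbers $S_1$ and $S_{-1}$ independent of $j$. The alternating sum of the equations \eqref{recursion} gives $2^{n-1}(S_1-S_{-1})=0$, because $\ZZ_0(a)$ and $\ZZ_{n+1}(a)$ are empty. Hence $E'_j(a)=\binom njE'_0(a)$, and (iii) follows from \eqref{recursion} and Pascal's rule.
\end{proof}

\parttitle{Part IV: An example}

\section{The transversal case}

Suppose that $\ord_pa(0)=1$ and that $p$ does not divide the discriminant of $a$. Then \eqref{recursion} can be checked by hand.

The roots of $a$ in $W$ are distinct modulo $p$, so $\CC_j(a)$ is finite \'etale over $W$. Exactly one root $t_1$ is divisible by $p$. The $p$-divisible group of $A$ has a corresponding direct factor of height $2$, and $Q$ is the $p$-torsion of this factor.

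If $t_1$ occurs in $\Lie(A)^0$, the factor has signature $(1,0)$. The subgroup $\alpha_p\subset Q_\F$ is then the unique Lagrangian, and it has charge $1$. Otherwise the factor has signature $(0,1)$ and the charge is $-1$. In either case the subgroup does not lift modulo $p^2$. So each point of $\CC_j(a)(\F)$, together with a Lagrangian away from $p$, gives one reduced point of $\ZZ_{j+1}(a)$ or of $\ZZ_j(a)$. This agrees with the value $\partial\!\Den=1$.

Among the $\binom nj$ CM types of signature $(n-j,j)$, there are $\binom{n-1}{j}$ of the first kind and $\binom{n-1}{j-1}$ of the second. These are the binomial coefficients of Theorem \ref{main}(iii).

\end{document}
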